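# Integer homology 3-spheres with arbitrarily large injectivity radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are closed hyperbolic integer homology 3-spheres whose injectivity radius is arbitrarily large at every point. More generally, the first homology can be any prescribed cyclic group.

## 1. Introduction

Cooper asked whether a closed hyperbolic 3-manifold of large enough injectivity radius must have positive first Betti number (Kirby's list, Problem 3.58). The best previous results are as follows.

- Calegari and Dunfield [CD] constructed *rational* homology spheres with injectivity radius tending to infinity, assuming GRH and part of the Langlands program. Boston and Ellenberg [BE] removed these assumptions. All of these manifolds have nontrivial first homology.
- Brock and Dunfield [BD] constructed *integer* homology spheres whose injectivity radius is large outside an arbitrarily small fraction of the volume. They left open whether it can be large everywhere, and even whether such a sequence can have a uniform positive lower bound on injectivity radius.
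- Guo [Gu] recently constructed cofinal towers with torsion-free homology. His manifolds are cusped and have positive first Betti number.

To my knowledge both questions of Brock and Dunfield have remained open. We answer them.

**Theorem 1.** *For every $R>0$ and every integer $h\ge 0$ there is a closed orientable hyperbolic 3-manifold $M$ with*
$$\operatorname{inj}(M)>R\qquad\text{and}\qquad H_1(M;\mathbb Z)\cong\mathbb Z/h .$$
*In particular, there are hyperbolic integer homology spheres of arbitrarily large injectivity radius.*

For an integer homology sphere, the Cheeger–Müller theorem gives logarithmic analytic torsion $\tau(M)=-\log\operatorname{vol}(M)$; see [BD, §1]. This yields the following.

**Corollary 2.** *There are closed hyperbolic 3-manifolds $M_j$ with $\operatorname{inj}(M_j)\to\infty$ for which $\tau(M_j)/\operatorname{vol}(M_j)$ tends to $0$, and not to the $L^2$-torsion $1/6\pi$.*

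Our manifolds are not constructed as covers of a fixed manifold, so this does not affect the Bergeron–Venkatesh conjecture on congruence towers.

**Idea of the proof.** Take a Heegaard splitting of $S^3$ with one component of the Hopf link in each handlebody. The $(\mathbb Z/k)^2$-cover branched over the link is again $S^3$. We change the gluing by a mapping class whose lift acts trivially on the homology of the covering surface, so the cover remains a homology sphere. We arrange that the new link complement is hyperbolic, and that its only short geodesics are cores of tubes, all of which are unwrapped by the cover.

The difficulty is that the gluing must depend on $k$, while the lengths of these cores must not. We construct a single mapping class $a$ that acts trivially on the homology of every cyclic cover dual to a certain curve (§6). Every character of $(\mathbb Z/k)^2$ factors through a cyclic quotient. Hence an iterated commutator of $k+1$ conjugates of $a$ acts trivially on the homology of the $(\mathbb Z/k)^2$-cover (§7).

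Controlling homology by inserting conjugates of Torelli elements into a Heegaard splitting comes from [BD]. Gluing metrics along pseudo-Anosov ends follows Namazi and Souto [NS]. The analytic input is a theorem from the preprint [HJ] of Hamenstädt and Jäckel, which extends work of Tian.

We fix $R>10$. It suffices to find $M$ with no closed geodesic shorter than $R/2$.

## 2. Geometric tools

### 2.1 Almost hyperbolic metrics

**Theorem A** (Hamenstädt–Jäckel). *There is $\varepsilon_0>0$ with the following property. Let $(M,\bar g)$ be a complete orientable 3-manifold of finite volume, hyperbolic outside a compact set on which the injectivity radius is at least $1$. Suppose that $|\sec+1|\le\varepsilon_0$, that $|\nabla \mathrm{Ric}|\le1$, and that*
$$\int_M e^{-d(x,y)/2}\,|\mathrm{Ric}+2\bar g|^2(y)\,dy\le\varepsilon_0\qquad\text{for all }x\in M. \tag{1}$$
*Then $M$ has a complete hyperbolic metric that is $1.01$-bilipschitz to $\bar g$.*

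This is [HJ, Theorem 2] with $\delta=1/4$ and $b=5/4$. Their condition on the thin part holds because $\bar g$ is hyperbolic there. Their weight $e^{b\,d(x,M_{\rm thick})-(2-\delta)d(x,y)}$ is at most $e^{-d(x,y)/2}$ when $y$ is in the thick part.

The *error* of a region is the integral of $|\mathrm{Ric}+2\bar g|^2$ over it.

### 2.2 Replacing tubes

Let $T$ be a flat torus and $\mu$ a simple closed geodesic on it, of length $|\mu|=2\pi\sinh r$. Then $T$ bounds a hyperbolic tube of radius $r$ with meridian $\mu$ and
$$\text{core length}=\frac{\operatorname{Area}(T)}{|\mu|\cosh r}=2\pi\tanh r\,\frac{\operatorname{Area}(T)}{|\mu|^2}. \tag{2}$$
The torus also bounds a cusp, which we regard as a tube of radius $\infty$. On the *shell* $-1\le t\le0$, the tube metric is
$$dt^2+\frac{\sinh^2(r+t)}{\sinh^2r}\,dx^2+\frac{\cosh^2(r+t)}{\cosh^2r}\,dy^2 .$$
For large $r$ this differs from the cusp metric by $O(e^{-2r})$ in $C^3$.

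We can therefore replace one tube bounded by $T$ with another, interpolating on the shell. If $r$ is the smaller radius, then $|\sec+1|$ and $|\nabla\mathrm{Ric}|$ are $O(e^{-2r})$, and
$$\text{error of the shell}=O\big(\operatorname{Area}(T)\,e^{-4r}\big). \tag{3}$$

We do this only when $T$ has systole at least $100$ and has an embedded outer collar of width $2R$. In a negatively curved manifold this forces injectivity radius at least $1$ on the shell.

### 2.3 Blocks

Let $P$ be the closed nonorientable surface of genus $6$, and let $P'$ be the complement of an open Möbius band in $P$. Let $Y_0\subset\Sigma_0$ be their orientation covers, with deck involution $\sigma_0$. Then $\Sigma_0\setminus Y_0$ is an annulus with nonseparating core $b_0$. Fix the following mapping classes.

- A pseudo-Anosov $\psi$ of $\Sigma_0$ with $\sigma_0\psi\sigma_0=\psi^{-1}$. For example, take $T_UT_V^{-1}T_U$, where $U,V$ are the preimages of two curves that fill $P$.
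- A pseudo-Anosov $\theta$ of $\Sigma_0$ independent of $\psi$.
- Independent pseudo-Anosovs $\varphi_1,\varphi_2$ of $P'$ that act trivially on $H_1(P')$. They exist in the group generated by the twists about two separating curves that fill $P'$, by [Iv] applied on $Y_0$. Extend them by the identity to $P$ and lift them to $\Sigma_0$.

These four classes and their inverses are the *letters*. For a letter $g$, let $Q_g$ be the infinite cyclic cover of its hyperbolic mapping torus. The fibre is $Y_0$ for a $\varphi$-letter, and $\Sigma_0$ otherwise.

For letters $g'\ne g^{-1}$, the *block* $Q_{g,g'}$ is the marked hyperbolic manifold with the negative ending lamination of $Q_g$ and the positive ending lamination of $Q_{g'}$. Its fibre is $Y_0$ if both are $\varphi$-letters, and $\Sigma_0$ otherwise. The curve $b_0$ is parabolic if at least one of them is a $\varphi$-letter. These manifolds exist by [Th, Oh], and $Q_{g,g}=Q_g$.

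We need the following standard fact; compare [NS] and [BD, §3].

**Lemma 3.** *Each end of a block is asymptotic to the corresponding $Q_g$. That is, the translates of any compact subset of $Q_g$ far into that end embed in the block, compatibly with markings, by maps tending to isometries in $C^\infty$. For a large compact subset, the images cover a neighbourhood of the end in the non-cuspidal part.*

*Proof.* Consider a positive end, with surface group representation $\rho$. Let $\lambda^\pm$ be the laminations of $g$, and let $c$ be a simple closed curve. In $\rho\circ g^j$, the lamination $\lambda^+$ has length zero and $g^{-j}c$ has constant length. After rescaling, $g^{-j}c\to\lambda^-$.

By the double limit theorem [Th], the sequence $\rho\circ g^j$ is precompact. By continuity of length [Br], every limit has ending laminations $\lambda^\pm$, so it is $Q_g$ by the ending lamination theorem [BCM]. The limit is doubly degenerate, so the convergence is strong by the covering theorem [Ca]. This gives the embeddings. Their images contain the geodesics $g^jc$, so consecutive images overlap and they exit the end. ∎

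## 3. The Heegaard surface

The holonomies of the four mapping tori are defined over a number field. The fibre representations of $\varphi_1,\varphi_2$ extend from $\pi_1Y_0$ to its HNN extension $\pi_1\Sigma_0$, because any two parabolics are conjugate over $\overline{\mathbb Q}$.

Take these four representations of $\pi_1\Sigma_0$, together with their precompositions with conjugation by an element of $\pi_1P'\setminus\pi_1Y_0$. All eight are defined over one number field, and all are discrete and faithful on $\pi_1Y_0$.

Let $q$ be a large prime that splits completely in this field. Reduce the eight representations modulo a prime above $q$. Let $N$ be the intersection of the kernels of the resulting maps to $\mathrm{PSL}_2(\mathbb F_q)$. Then $N$ is normal in $\pi_1P$.

Let $\Sigma\to P$ be the corresponding cover. Let $Y\subset\Sigma$ be a component of the preimage of $P'$, and let $G_Y$ be the deck group of $Y\to P'$.

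Put $s=\log q$. The symbols $C,\kappa,\delta$ and all implied constants are positive and independent of $q$. The constants $C,\kappa$ may change from line to line. Two sets are *far* apart if their distance is at least $\kappa s$.

**Lemma 4.** *For large $q$ the following hold.*

1. *For each letter $g$, every nontrivial element of $N\cap\pi_1Q_g$ moves a fixed base point $o\in\mathbb H^3$ by at least $\kappa s$. If it is loxodromic, its translation length is at least $\kappa s$.*
2. *The cover of each block determined by $N$ has no closed geodesic of length at most $3R$.*
3. *For $\Lambda=\pi_1P$ or $\pi_1P'$, the Cayley graphs of $\Lambda/(N\cap\Lambda)$ with respect to fixed generators are expanders. They have between $q$ and $q^C$ vertices.*
4. *$G_Y$ is generated by its orientation-reversing involutions, and there are at least $q$ of these.*

*Proof.* (1) Let $\gamma$ lie in the mapping torus group, and put $d=d(o,\gamma o)$. Cut the segment $[o,\gamma o]$ into bounded pieces and cusp excursions. This writes $\gamma$ as a product of $O(1+d)$ factors, each in a fixed finite set or in one of finitely many cusp groups. The logarithms of the Euclidean lengths of the parabolic factors sum to $O(1+d)$. So the entries of $\gamma$ have logarithmic height $O(1+d)$.

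A nontrivial congruence $\gamma\equiv\pm1$ modulo a prime above $q$ therefore forces $d\ge\kappa s$. Every loxodromic axis has a translate meeting a fixed ball, and the congruence kernel is normal in the mapping torus group. This gives the bound on translation length.

(2) By Lemma 3, geodesics of length at most $3R$ far out in an end have length at most $4R$ in the corresponding $Q_g$. They are excluded by (1). Only finitely many others remain, and they survive modulo large $q$ in the holonomy of $\psi$.

(3) Salehi Golsefidy and Varjú [SV, Theorem 1] prove that the reductions modulo large primes of a finitely generated subgroup of $\mathrm{GL}_m(\mathbb Q)$ are expanders if the identity component of its Zariski closure is perfect.

Take the sum of our adjoint representations, restrict scalars to $\mathbb Q$, and induce to $\Lambda$ from its orientation-preserving subgroup. The identity component of the Zariski closure lies in a product of copies of $\mathrm{PGL}_2$ and maps onto each factor. So it is semisimple. Our finite group is a quotient of the reduction modulo $q$. Its order is at most $2q^{24}$, and the lower bound follows from the next paragraph.

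(4) By Dickson's classification, a proper subgroup of $\mathrm{PSL}_2(\mathbb F_q)$ is metabelian or has exponent dividing $60$. Such subgroups satisfy a fixed law. Hence the free group $\pi_1Y_0$ maps onto each of the eight factors for large $q$. The orientation-preserving subgroup $G_Y^+$ is thus a subdirect product of simple groups, so $G_Y^+\cong\mathrm{PSL}_2(\mathbb F_q)^j$ for some $j\geq1$.

The map $\mathrm{Aut}(G_Y^+)=\mathrm{PGL}_2(\mathbb F_q)\wr S_j\to\mathrm{Out}(G_Y^+)$ splits, and $G_Y^+$ has trivial centre. Hence $G_Y\setminus G_Y^+$ contains an involution $\sigma$.

The subgroup generated by all such involutions is normal. If it missed a simple factor, it would centralize that factor. It would then contain $\sigma t$ for an involution $t$ of the factor, a contradiction. Finally, an element of order $q$ acts nontrivially by conjugation on this generating set, so the set has at least $q$ elements. ∎

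For each $q$, replace the letters by powers that preserve $N$ and act trivially on $\pi_1\Sigma_0/N$, and lift them to $\Sigma$. This does not change the blocks. We also arrange that the lifts of the $\varphi_i$ commute with the deck group of $\Sigma\to P$ and fix each lift of $b_0$ pointwise. Each lift of $b_0$ is nonseparating, since it projects to a nonzero homology class.

## 4. Curves with large tubes

We work in one of two settings:

- $\Lambda=\pi_1P$ and $S=\Sigma$, with the geometry of $Q_\psi$;
- $\Lambda=\pi_1P'$ and $S=Y$, with the geometry of $Q_{\varphi_i}$.

The involution $\sigma_0$ inverts $\psi$ and commutes with $\varphi_i$. So in each setting Mostow rigidity extends the fibre representation to a free discrete action of $\Lambda$ on $\mathbb H^3$. In the first setting $\sigma_0$ exchanges the ends of $Q_\psi$, and the quotient is the orientable $\mathbb R$-bundle over $P$.

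Let $K$ be the trivial group, or the group generated by an orientation-reversing deck involution of $S$. Embed the base surface as the zero section of $\mathbb H^3/\Lambda$, truncated at the cusps, and lift. This places $S/K$ in the hyperbolic manifold
$$\mathcal N_K=\big(\mathbb H^3/(N\cap\Lambda)\big)/K.$$
Distances $d$ are measured in $\mathcal N_K$. By Lemma 4(1), applied to squares if $K\ne1$, every essential loop through a point of $S/K$ has length at least $\kappa s$.

Fix a one-vertex cell structure on $P$, or a one-vertex spine of $P'$, with two edges $\xi,\eta$ that are two-sided curves crossing once. Its preimage in $S$ is a Cayley graph. A ball of radius $r$ contains at most $Ce^{2r}$ vertices.

### 4.1 Generic paths

Let $p_t$ be the transition function of the lazy random walk on this Cayley graph, and let $\nu$ be the number of vertices. By expansion, $|p_t-1/\nu|\le\lambda^t$ for a fixed $\lambda<1$. Choose $t_0=O(s)$ with $1/(2\nu)\le p_t\le2/\nu$ for all $t\ge t_0$.

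Put $\tau(t)=\min(t,3t_0-t)$. A path $X_0,\dots,X_{3t_0}$ is *generic* for a set of vertices $W$ if, for all $t,t'$,
$$d(X_t,W)\ge\kappa_0\tau(t)-\sqrt s,\qquad d(X_t,X_{t'})\ge\kappa_0\min(\tau(t),|t-t'|)-\sqrt s .$$

**Lemma 5.** *There is $\kappa_0>0$, independent of $q$, such that the random walk conditioned on any two endpoints in $S$ is generic for $W$ with probability $1-o(1)$. This is uniform over $|W|\le s^3$.*

*Proof.* Consider the second inequality for fixed $t,t'$, and put $u=\min(\tau(t),|t-t'|)$. At most $B=Ce^{2\kappa_0u-2\sqrt s}$ vertices lie within $\kappa_0u-\sqrt s$ of a given vertex.

The times $t,t'$ cut the walk into three intervals, one of length at least $t_0$. The transition factor of that interval, divided by $p_{3t_0}$, is at most $4$. One of the other two intervals has length at least $u$. Summing over $X_t$ and $X_{t'}$ bounds the failure probability by $4B(\lambda^u+1/\nu)$.

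Since $u=O(s)$ and $\nu\ge e^s$, this is $O(e^{-2\sqrt s})$ if $\kappa_0$ is small. The same bound holds for the first inequality and one point of $W$. There are $O(s^4)$ conditions in all. ∎

### 4.2 Sparse graphs

A graph $\Theta$ with $O(s)$ edges, mapped to the graph of $S/K$, is *sparse* if its path metric $d_\Theta$ satisfies
$$\min\big(d_\Theta(p,p'),s\big)\le C\big(d(p,p')+\sqrt s\big)\qquad(p,p'\in\Theta).$$
We use the following properties, nested only a bounded number of times.

**(S1)** Adding a vertex or edge far from a sparse graph keeps it sparse. So does attaching, at both ends, a path that is generic for a set $W\supset\Theta$.

Indeed, if $X_t$ is at distance $r$ from $p\in\Theta$, then it is within $C(r+\sqrt s)$ steps of an endpoint. Sparseness applies to that endpoint and $p$. For two points of the path at distance $r$, either $|t-t'|\le C(r+\sqrt s)$, or the problem reduces to the case just treated. The same estimate shows that a subset of $W$ far from both endpoints is far from the whole path.

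**(S2)** Distinct lifts to $\mathbb H^3$ of a connected sparse graph are far apart. Otherwise a short segment between them would close up, along a short path in $\Theta$, to a short essential loop. For the same reason, the preimage in $S$ of a sparse graph in $S/K$ is sparse.

A *cross* centred at a vertex $p$ consists of two *horizontal arms* $p\xi^{\pm j}$ and two *vertical arms* $p\eta^{\pm j}$, for $0\le j\le\epsilon s$. The elements $\xi,\eta$ are loxodromic with no common fixed point, so crosses are embedded and sparse for small fixed $\epsilon$.

We take $\epsilon$ so small that every deck involution moves a cross far from itself. We also require that all but at most $\sqrt q$ crosses are far from any given set of $O(s)$ vertices. This is possible by the bound on balls.

Start with boundedly many crosses that are far apart, and join some of their tips in pairs by *chords*, using (S1). Points of the resulting graph with the same image are $O(\sqrt s)$ steps apart. The map is injective near the centres. So erasing loops of length $O(\sqrt s)$ along the arcs between centres makes the graph embedded. The erased loops are null-homotopic, and the graph remains sparse.

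We call the result a *frame*. Subgraphs made of whole arcs and unused arms are again sparse, since each arc has length at least $\kappa s$. We call these frames too. An unused arm is *free*, and $\Theta^\circ$ denotes $\Theta$ without its free arms.

A *sparse curve* is an embedded sparse circle of length at least $\kappa s$. Every simple cycle in a frame is one.

**Lemma 6.** *Suppose $\mathcal N_K$ is orientable. A sparse curve $c$ lies at Hausdorff distance $O(\sqrt s)$ from a closed geodesic of length between $\kappa s$ and $Cs$. This geodesic has an embedded tube of radius $2\delta s$, and $c$ is isotopic to it within the tube of radius $\delta s$.*

*Proof.* Rescale $\mathbb H^3$ by $1/\sqrt s$. A lift of $c$ becomes a local quasigeodesic with fixed constants, at a scale tending to infinity. By the local-to-global principle and the Morse lemma, it lies at unscaled Hausdorff distance $O(\sqrt s)$ from a loxodromic axis. The lower length bound follows from Lemma 4(1). By (S2), the geodesic is primitive and has an embedded tube of radius $2\delta s$.

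Let $V$ be the tube of radius $\delta s$. The cover of $\mathcal N_K$ associated to $c$ is an $\mathbb R$-bundle over an annulus or Möbius band with core $c$. So the complement of $c$ in this cover has fundamental group $\mathbb Z^2$. The complement of $V$ in the cover is a product, so $\pi_1(V\setminus c)=\mathbb Z^2$. Hence $c$ is a core of $V$. ∎

The torus $\partial V$ has area $O(se^{2\delta s})$, and every slope on it has length at least $2\pi\sinh\delta s$. By (3):

**(S3)** Drilling a sparse curve, or performing any Dehn surgery on it, creates a shell of error $O(se^{-2\delta s})$. This bound is independent of the slope.

**Lemma 7.** *Let $S=\Sigma$ and $K=1$. Let $\Theta$ be a connected frame that contains a cycle. Suppose each boundary component of its regular neighbourhood runs along a free arm.*

1. *$\Sigma\setminus\Theta^\circ$ is connected. Thus $H_1(\Theta)$ injects into $H_1(\Sigma)$ over any field.*
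2. *Given two free tips $y,y'$, there is a family of chords from $y$ to $y'$, each extending $\Theta$ to a frame, such that the loops formed by pairs of these chords generate $\pi_1(\Sigma\setminus\Theta^\circ)$.*

*Proof.* Any two free tips can be joined by a chord, which proves (1). As $\Sigma$ has large genus, both $\Theta^\circ$ and its complement are $\pi_1$-injective.

Let $V\subset\Sigma$ be a compact subsurface containing all points within $\kappa s$ of $\Theta$, and contained in the set of points within $\kappa s+1$. For small $\kappa$, (S2) shows that the image of the fundamental group of each component of $V$ is conjugate into $\pi_1\Theta$.

Fill in the discs bounded by inessential components of $\partial V$. The component containing $\Theta$ becomes a regular neighbourhood of $\Theta$. The others become discs, or annuli parallel to its boundary. So one component of $\Sigma\setminus V$ carries all of $\pi_1(\Sigma\setminus\Theta^\circ)$. The cells meeting this component give a connected subgraph $\Omega$ that is far from $\Theta$ and carries the same group.

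For each vertex $p\in\Omega$, choose independent random paths $\gamma_p$ from $y$ to $p$ and $\gamma'_p$ from $p$ to $y'$. For each oriented or constant edge $e$ of $\Omega$, from $p$ to $p'$, we require that $\gamma_p$ be generic for $\Theta\cup e$ and that $\gamma'_{p'}$ be generic for $\Theta\cup e\cup\gamma_p$.

Each requirement fails with probability $o(1)$, and shares a variable with boundedly many others. By the Lovász local lemma, all can hold at once. By (S1), each path $\gamma_p\,e\,\gamma'_{p'}$ then gives a chord. Pairs of these chords give the loops $\gamma_p\,e\,\gamma_{p'}^{-1}$, which generate. ∎

## 5. Admissible words

For a prime $k$, a *state* is a homomorphism $\alpha:H_1(\Sigma)\to\mathbb F_k^2$ whose two components have nonzero cup product. When we read a word $f_1f_2\cdots$ of mapping classes starting from $\alpha$, the state after $j$ terms is $\alpha\circ f_1\cdots f_j$. The word is *admissible* if, at each Dehn twist power $T_c^m$ in it, the current state is nonzero on $c$.

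**Proposition 8.** *There is a finite set $\mathcal C$ of sparse curves in $\Sigma$ with the following property. For every prime $k$ and every state, every element of $\mathrm{Mod}(\Sigma)$ is an admissible word in the twists $T_c^{\pm1}$, $c\in\mathcal C$.*

*Proof.* Let $\mathcal C$ consist of all sparse curves, with constants weak enough to include those constructed below. It is finite and does not depend on $k$.

*Generation.* Join twenty crosses cyclically along their horizontal arms, to form a curve $u$. It is nonseparating by Lemma 7. Select two opposite crosses, and take the chords of Lemma 7 between their left tips. Each chord forms two curves $c',c''$ with the two halves of $u$. One further chord, from a left tip to the opposite right tip, forms with half of $u$ a curve $v$ with geometric intersection number one with $u$. Call $u$, $v$ and all the $c',c''$ *primary*, and let $\mathcal G$ be the group generated by their twists.

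Cut $\Sigma$ along $u$ and collapse the left boundary to a marked point. Each left chord becomes a simple loop, and $T_{c'}T_{c''}^{-1}$ becomes the point push along this loop or its inverse [FM, §4.2]. By Lemma 7 these generate all point pushes.

Point pushes act transitively on simple arcs from the marked point to the other boundary. Since $T_u\in\mathcal G$, the group $\mathcal G$ carries $v$ to every curve meeting $u$ once. So it contains the twists about all such curves.

If $v'$ meets $u$ once, then $T_uT_{v'}(u)=v'$. Hence the $\mathcal G$-orbit of $u$ is closed under passing to a curve that meets a given one once. Any two nonseparating curves are joined by a chain of such steps, and their twists generate $\mathrm{Mod}(\Sigma)$ [FM, Chapter 4]. Therefore $\mathcal G=\mathrm{Mod}(\Sigma)$.

*Admissibility.* It remains to rewrite $T_c$ when $c$ is primary and the current state has $\alpha(c)=0$. We work over $\mathbb F_k$. The components of $\alpha$ are dual to a symplectic plane $\Pi\subset c^\perp$.

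The curve $c$ passes horizontally through nine consecutive crosses whose vertical arms are free. Keep only $c$ and these arms. We will attach a left chord between crosses $2$ and $6$, and a right chord between crosses $4$ and $8$. The odd crosses ensure that Lemma 7 always applies. Closing the chords along $c$ gives homology classes $l$ and $r$.

By Lemma 7, differences of the possible classes $l$ span $c^\perp$. So we may take $\alpha(l)\ne0$. Differences of the possible $r$ then span $\langle c,l\rangle^\perp$. The map $\alpha$ is nonzero on this space, because $\Pi$ is not isotropic. So we may also take $\alpha(r)\neq0$.

The classes $c,l,r$ are independent by Lemma 7(1). They are pairwise orthogonal, because the frame has a planar neighbourhood. So $l$ and $r$ do not both lie in $\Pi+\langle c\rangle$. By symmetry, suppose $l$ does not. Then $\Pi\cap\langle c,l\rangle=0$, so $\alpha$ has rank two on $\langle c,l\rangle^\perp$. Choose the right chord again, so that $\alpha(l)$ and $\alpha(r)$ are linearly independent.

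Now $c$ and the two chords form a tetrahedral graph whose neighbourhood is a four-holed sphere. Its four triangles and three quadrilaterals are the seven curves of a lantern relation [FM, §5.1], and $c$ is one of the quadrilaterals. Modulo $c$, the other six curves have classes $\pm l$, $\pm r$ and $\pm l\pm r$. So $\alpha$ is nonzero on each of them.

These classes are pairwise orthogonal, so twisting does not change the values of the state on them. The lantern relation therefore writes $T_c^{\pm1}$ as an admissible word. ∎

## 6. A mapping class that is trivial on cyclic covers

Fix $\varphi=\varphi_i$ and work in the second setting of §4. Let $\bar Y$ be $Y$ with its boundary capped by discs, and put $\mathbf H=H_1(\bar Y;\mathbb Q)$.

Each orientation-reversing involution $\sigma\in G_Y$ negates the intersection form. So its fixed space $L_\sigma\subset\mathbf H$ is a Lagrangian, and it is preserved by $\varphi$.

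By Lemma 4(4), $I=\bigcap_\sigma L_\sigma$ is the space of $G_Y$-invariants. It is a quotient of $H_1(P';\mathbb Q)$, so $\varphi$ acts trivially on $I$ and on its dual $\mathbf H/I^\perp$. Also $I^\perp=\sum_\sigma L_\sigma$.

Call a sparse curve in $Y$ *$\sigma$-symmetric* if it is the preimage of a one-sided curve in $Y/\sigma$. Its class lies in $L_\sigma$.

**Lemma 9.** *Fix $\sigma$ and two edge loops $\ell,\ell'$ in $Y$ of length $O(s)$. There is a curve $w$, symmetric for some $\sigma'$, and there are $\sigma$-symmetric curves, each crossing $w$ exactly once, whose span contains $(1+\sigma)[\ell]$ and $(1+\sigma)[\ell']$.*

*Proof.* Put $W=\ell\cup\ell'\cup\sigma\ell\cup\sigma\ell'$, and choose a cross $X$ far from $W$. The deck group acts freely on vertices and has at least $q$ orientation-reversing involutions. So one of them, $\sigma'$, moves $X$ far from $W\cup\sigma X$.

Take $K=\langle\sigma'\rangle$. Join one vertical tip of $X$ to the $\sigma'$-image of the other, by a path generic for $W\cup X\cup\sigma X$. This gives a $\sigma'$-symmetric curve $w$. It is far from $W$, from $\sigma X$, and from the horizontal tips $y,y'$ of $X$. It crosses the horizontal arms once, at the centre.

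Now take $K=\langle\sigma\rangle$. For the vertices $p$ of $\ell\cup\ell'$, choose paths $\gamma_p$ from $y$ to $p$, and then paths $\gamma'_p$ from $p$ to $\sigma y'$. Make each generic for $X\cup w\cup W$ and all earlier paths. By (S1), they all avoid $w\cup\sigma w$.

Let $e$ be an edge of $\ell\cup\ell'$, possibly constant, from $p$ to $p'$. The horizontal arms, the path $\gamma_pe\gamma'_{p'}$, and their $\sigma$-images form a $\sigma$-symmetric curve crossing $w$ once. Differences of the classes of these curves give $(1+\sigma)[\gamma_pe\gamma_{p'}^{-1}]$. Summing along $\ell$ or $\ell'$ proves the lemma. ∎

Loops of length $O(s)$ generate $H_1(Y)$, because the Cayley graph has diameter $O(s)$. Let $\mathcal V$ be the finite set of all curves supplied by Lemma 9, including the curves $w$, for all $\sigma$ and all pairs of these generators. These curves are nonseparating, and their classes span $I^\perp$.

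**Lemma 10.** *There are $v_1,\dots,v_J\in\mathcal V$ with the following property. For every $D\ge1$ and every sufficiently divisible $m\ge(J+1)D$, there are integers $m_j$ such that*
$$\varphi^DT_{v_1}^{m_1}\varphi^DT_{v_2}^{m_2}\cdots\varphi^DT_{v_J}^{m_J}\varphi^{m-JD} \tag{4}$$
*acts trivially on $I$, on $I^\perp/I$ and on $\mathbf H/I^\perp$. The same holds if all the twists are shifted later by a fixed multiple of $D$, provided $m$ is increased accordingly.*

*Proof.* Only the symplectic space $\mathbf W=I^\perp/I$ needs attention. Let $\Delta\le\mathrm{Sp}(\mathbf W)$ be generated by the transvections $T_v$, $v\in\mathcal V$.

Call a subset of $\Delta$ *bounded* if it lies in a fixed finite product $\langle T_{u_1}\rangle\cdots\langle T_{u_j}\rangle$ with $u_i\in\mathcal V$. Products of bounded sets are bounded, and so are their conjugates by fixed elements of $\Delta$. Fix $\sigma$ and put $L=L_\sigma/I$.

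*Step 1: a lattice in the unipotent group of $L$ is bounded.* The group acting trivially on $L$ and $\mathbf W/L$ is the additive group $\mathrm{Sym}^2L$. The transvection $T_x$ corresponds to $x^2$.

Suppose $v,v'\in\mathcal V$ lie in $L$ and satisfy $\langle v,w\rangle=\langle v',w\rangle=1$ for some $w\in\mathcal V$. The element $(T_vT_w)^3$ acts as $-1$ on the plane spanned by $v,w$, and as the identity on its orthogonal complement. It therefore sends $v'$ to $v'-2v$. The product $vv'$ lies in the span of $v^2$, $v'^2$ and $(v'-2v)^2$.

By Lemma 9, the squares of vectors in $L\cap\Delta\mathcal V$ thus span $\mathrm{Sym}^2L$. Finitely many of them generate a lattice, and this lattice is bounded.

*Step 2: some $\gamma\in\Delta$ has $\gamma L\cap L=0$.* Suppose $0\ne x\in\gamma L\cap L$. Choose $v\in\mathcal V$ with $\langle v,x\rangle\ne0$. If $y\in\gamma L$ and $T_vy\in L$, then pairing with $x$ gives $\langle y,v\rangle=0$. So
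$$T_v\gamma L\cap L=\gamma L\cap L\cap v^\perp,$$
which has smaller dimension. Iterating proves the claim.

*Step 3: the powers $\varphi^{-m}$, for $m$ sufficiently divisible, form a bounded set.* Use dual bases of $L$ and $\gamma L$. For symmetric $X$ put
$$U_+(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\qquad U_-(X)=\begin{pmatrix}1&0\\X&1\end{pmatrix}.$$
By Steps 1 and 2, there is $m_0\geq 1$ such that the matrices $U_\pm(X)$, with $X$ integral and divisible by $m_0$, form a bounded set.

Let $E_0$ be the matrix of $\varphi^{-1}$ on $L$. Every rational matrix is conjugate to its transpose by a symmetric matrix [TZ]. So there is a nonsingular symmetric integral matrix $B$, divisible by $m_0$, with $E_0B=BE_0^T$.

Put $E=E_0^m$ and $B'=B^{-1}(E-1)$. Since $\varphi$ preserves $L$, we have $\varphi^{-m}=\operatorname{diag}(E,E^{-T})\,U_+(X)$ for some $X$. Direct multiplication gives
$$\operatorname{diag}(E,E^{-T})=U_-(-B'E^{-1})\,U_+(B)\,U_-(B')\,U_+(-E^{-1}B),$$
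and all four arguments are symmetric.

The map $\varphi$ preserves a lattice. So for sufficiently divisible $m$, the matrix $\varphi^{-m}$ is integral and congruent to $1$ modulo any prescribed integer. Then $X$ and the four arguments are integral and divisible by $m_0$. This proves Step 3.

*Step 4: spacing the twists.* Put $\Phi=\varphi^D$. The word (4) equals $\prod_jT_{\Phi^jv_j}^{m_j}\cdot\varphi^m$.

Let $e$ be the rank of the lattice of symmetric 2-tensors over $H_1(\bar Y;\mathbb Z)$. Since $\Phi$ is an automorphism of this lattice, Cayley–Hamilton writes $v^2$ as an integer combination of $(\Phi^jv)^2$ over any $e$ consecutive values of $j$.

For $v\in\mathcal V$, all the $\Phi^jv$ lie in one Lagrangian $L_{\sigma'}$, where transvections add. So on $\mathbf H$, every power of $T_v$ is a product of powers of these $e$ transvections $T_{\Phi^jv}$. Apply this, on successive ranges of $j$, to each factor in the bounded expression for $\varphi^{-m}$. ∎

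Fix one lift $b\subset\Sigma$ of $b_0$. Apply Lemma 10 in every component of the preimage of $Y_0$, using disjoint ranges of positions in one power of $\varphi_i$. Call the resulting word $a_i$, for $i=1,2$. Put
$$a=[[[[a_1,a_2],a_1],a_1],a_1],$$
written as a nonempty reduced word in $a_1^{\pm1},a_2^{\pm1}$. It depends on $D$. The number of twist powers in it, and the number of changes of letter, are bounded independently of $D$.

**Proposition 11.** *For every $k\ge1$, some lift of $a$ acts trivially on the first homology of the $k$-fold cyclic cover of $\Sigma$ dual to $b$.*

*Proof.* The cover consists of $k$ copies of $\Sigma$ cut along $b$. Let $a_i$ act on each copy.

Let $\mathbf B$ be the rational span of all lifts of $b_0$ in the cover. Each $a_i$ acts trivially on $\mathbf B$, and hence on $H_1/\mathbf B^\perp$. The quotient $\mathbf B^\perp/\mathbf B$ is a sum of copies of $\mathbf H$, which we filter by $I\subset I^\perp$.

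So $a_1$ and $a_2$ act trivially on the five successive quotients of a common filtration. They generate a nilpotent group of class at most four, in which $a$ is trivial. ∎

## 7. Proof of Theorem 1

The parameters are chosen in the order $q$, $D$, $k$, $n$. First fix $q$ so large that all the preceding statements hold, and that every shell in (S3) has error below $\varepsilon_0/10$ and satisfies the pointwise bounds of Theorem A. We also require the geodesics of Lemma 6 to have length greater than $2R$.

### 7.1 The handlebodies

Let $\sigma$ be an orientation-reversing deck involution of $\Sigma$. Work in the first setting of §4, with $K=\langle\sigma\rangle$. Then $\mathcal N_K$ is the interior of the orientable interval bundle over $\Sigma/\sigma$, whose boundary is $\Sigma$. Its end is isometric to either end of the $N$-cover of $Q_\psi$.

Take two crosses that are far apart. In each, join one horizontal tip to the $\sigma$-image of the other. This gives two one-sided sparse curves $c_1,c_2\subset\Sigma/\sigma$ that are far apart.

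Let $F$ be the complement of a Möbius neighbourhood of $c_1$. The bundle over this Möbius band is a solid torus, attached along the annulus over $\partial F$. Replace it by a solid torus in which that annulus is longitudinal. This is a Dehn surgery on $c_1$. The result $H$ is homeomorphic to the interval bundle over $F$, so it is a handlebody with boundary $\Sigma$. The new core is isotopic to $\partial F$.

Put $L_1=c_2\subset H$. Splitting a Möbius band with core $c_2$ off $F$ gives a boundary connected sum $H=V\natural H_0$, where $V$ is a solid torus with core $L_1$. Let $(H',L_2)$ be a second copy of $(H,L_1)$, and put $L=L_1\cup L_2$.

Let $X$ be a manifold with a genus-one Heegaard splitting and $H_1(X)=\mathbb Z/h$. Stabilize this splitting inside a ball that misses the two cores. We obtain $f\in\mathrm{Mod}(\Sigma)$ such that
$$H\cup_fH'=X,\qquad X\setminus L\cong T^2\times\mathbb R,$$
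and both copies of $H_0$ lie in that ball.

For a prime $k$, let $\alpha:H_1(X\setminus L)\to A=\mathbb F_k^2$ be reduction modulo $k$. It has three properties.

- It restricts to a state on $\Sigma$.
- It is nonzero on $\partial F$ in each handlebody. Indeed, modulo classes from $H_0$, this curve is a primitive class on the torus around $L_i$.
- The associated $A$-cover of $X$, branched over $L$, is homeomorphic to $X$.

### 7.2 The gluing word

Let $\mathcal D\subset H_1(\Sigma)$ be the set of classes of the lifts of $b_0$ and of the twisting curves in $a$, transported to the start of $a$. These are primitive classes. Since $a$ acts trivially on $H_1(\Sigma)$, the same set serves for $a^{-1}$.

Let $k>|\mathcal D|$ be prime. Let $n$ be any positive multiple of the orders of $\psi$ and $\theta$ on $H_1(\Sigma;\mathbb F_k)$. From now on, admissibility also requires the state to be nonzero on every lift of $b_0$ at each occurrence of $a^{\pm1}$.

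**Lemma 12.** *For every state $\alpha$ there is an admissible word $Z_\alpha$ that preserves $\alpha$ and has a lift acting trivially on the homology of the $A$-cover $\Sigma_\alpha$. It is an iterated commutator of the words $z_j$ defined below, and it begins and ends with nonzero powers of $\theta^n$. Only the exponents of $\psi$ and $\theta$ depend on $n$.*

*Proof.* Let $\beta\in H^1(\Sigma;\mathbb F_k)$ be dual to $b$. The classes $\beta'$ with $\beta\smile\beta'=\alpha_1\smile\alpha_2$ form an affine hyperplane not containing $0$. Each class in $\mathcal D$ is killed by at most a fraction $1/k$ of them. So some such $\beta'$ is nonzero on every class in $\mathcal D$.

Let $\chi_1,\dots,\chi_{k+1}$ represent the nonzero linear forms on $A$ up to scalars. Complete $\chi_j$ to a basis of determinant one. Let $\alpha^{(j)}$ be the state with coordinates $(\beta,\beta')$ in this basis.

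By Witt's theorem and the surjectivity of $\mathrm{Mod}(\Sigma)\to\mathrm{Sp}(H_1(\Sigma;\mathbb F_k))$, some mapping class takes $\alpha$ to $\alpha^{(j)}$. By Proposition 8, write it as an admissible word $T_1\cdots T_r$. Put
$$u_j=\theta^{jn}\,\psi^nT_1\psi^n\cdots T_r\psi^n,\qquad z_j=u_j\,a\,u_j^{-1}.$$
The words $z_j^{\pm1}$ are admissible and preserve $\alpha$.

Every lift of $z_j$ to $\Sigma_\alpha$ commutes with $A$, so it preserves the character decomposition of $H_1(\Sigma_\alpha;\mathbb C)$. We have $\chi_j\circ\alpha^{(j)}=\beta$. So by Proposition 11, some lift of $z_j$ is the identity on every summand whose character is trivial on $\ker\chi_j$. Every character of $A$ is trivial on some $\ker\chi_j$. Hence
$$Z_\alpha=[\cdots[[z_1,z_2],z_3],\dots,z_{k+1}]$$
has a lift that is the identity on every summand.

Adjacent factors $z_j^{\pm1},z_{j'}^{\pm1}$ in this commutator have $j\ne j'$. So the powers of $\theta$ between them combine to the nonzero power $\theta^{(j'-j)n}$. ∎

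Now write the map $f$ of §7.1 as a word $T_1\cdots T_r$ admissible for $\alpha$. Let $Z_j$ be the word of Lemma 12 for the state after $j$ twists. Define
$$w=\psi^nZ_0\psi^{-n}Z_0\cdot\prod_{j=1}^r\Big(\psi^{-n}Z_{j-1}\,\psi^nT_j\psi^n\,Z_j\,\psi^{-n}Z_j\Big)\cdot\psi^{-n}Z_r\psi^n .$$

This word is admissible, and deleting the $Z_j$ leaves the mapping class $f$. So $w=zf$, where $z$ preserves $\alpha$ and has a lift acting trivially on $H_1(\Sigma_\alpha;\mathbb Z)$.

It follows that $\alpha$ extends over
$$M'=(H\cup_wH')\setminus L,$$
with the same restrictions to the two sides as before. Let $M$ be the corresponding $A$-cover of $H\cup_wH'$, branched over $L$. It is obtained from the branched cover $X$ by regluing along $\Sigma_\alpha$, using a map that is trivial on homology. By Mayer–Vietoris,
$$H_1(M;\mathbb Z)\cong\mathbb Z/h. \tag{5}$$

### 7.3 The geometry of $M'$

Delete the twists from $w$. What remains is a product of *runs* $g^j$, in which consecutive letters are neither equal nor inverse. The $\varphi$-runs have length at least $D$, and the others have length at least $n$. The twists are separated from each other, and from the ends of their runs, by the same amounts.

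For each run $g^j$, take $j$ periods of $Q_g$. For each change of letter from $g$ to $g'$, take the block $Q_{g,g'}$. Using Lemma 3, pass from the metric of a block to the metric of a run by a cutoff over one period. Do this about $D/3$ periods from the ends of a $\varphi$-run, and about $n/3$ periods from the ends of any other run. Call these regions *seams*.

In a $\varphi$-run, first perturb the almost-isometry so that it is an isometry on a collar of the horospherical boundary. This is possible because all rank-one cusps are isometric. Then glue the non-cuspidal parts, and attach cusps to the resulting flat tori.

We obtain a metric on the mapping cylinder over $\Sigma_0$, with one copy of $b_0$ removed for each occurrence of $a^{\pm1}$. Make the same choices at all occurrences of $a$, and likewise for $a^{-1}$.

Lift this metric to $\Sigma$. The letters preserve $N$, so each block lifts to the cover in Lemma 4(2). The first and last runs are $\psi$-runs, so they continue isometrically into two copies of $\mathcal N_K$. Now make the following replacements, as in §2.2.

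1. For each twist power in $w$, perform the corresponding surgery on the tube of Lemma 6.
2. In each copy of $\mathcal N_K$, perform the surgery on $c_1$ and replace the tube around $c_2$ by a cusp.
3. Fill the cusp of each removed lift of $b_0$ along its meridian $\mu$. Use the horotorus on which that lift has length $100$.

For $\delta$ small, Lemma 4(1) shows that the tubes in items 1 and 2 lie where the injectivity radius is at least $\kappa s$. So they miss the cusp regions in item 3. For large $D$ and $n$ they also miss each other and the seams. The result is a complete finite-volume metric $\bar g$ on $M'$, which is hyperbolic outside the seams and shells. The injectivity radius on the seams is at least $1$, again by Lemma 4(1).

*Choice of $D$.* Consider one occurrence of $a^{\pm1}$. The numbers of seams and shells in it are bounded independently of $D$. As $D\to\infty$:

- The errors and curvature defects of the seams in its $\varphi$-runs tend to zero, by Lemma 3.
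- In item 3, $|\mu|\to\infty$ and the torus has area at most $100|\mu|$. So by (3), the errors and curvature defects of these shells tend to zero.
- The distances between its twist shells tend to infinity. This is true before filling. It remains true afterwards, because the tubes of item 3 converge to cusps at bounded depth.

Each twist shell has error below $\varepsilon_0/10$. So we may fix $D$ such that one occurrence of $a^{\pm1}$ contributes at most $\varepsilon_0/2$ to (1), for every $x$.

With $D$ fixed, the inserted solid tori belong to a finite list. This list comes from $a^{\pm1}$, from the twists $T_c^{\pm1}$ with $c\in\mathcal C$, and from $c_1$. Hence **their cores have length at least some $\varepsilon_1>0$ that is independent of $k$ and $n$.**

*Choice of $n$.* For fixed $k$, the total number of seams and shells does not depend on $n$. As $n\to\infty$, the errors and curvature defects of the remaining seams tend to zero. The occurrences of $a^{\pm1}$, the remaining twist shells and the two ends also move arbitrarily far apart. So for each $k$ we can choose $n$ such that Theorem A applies. It gives a hyperbolic metric $g_1$ on $M'$ that is $1.01$-bilipschitz to $\bar g$.

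**Lemma 13.** *Every closed $g_1$-geodesic shorter than $R$ is homotopic to a multiple of the core of an inserted solid torus. The map $\alpha$ is nonzero on each such core.*

*Proof.* Take the $\bar g$-geodesic in the same homotopy class. It is shorter than $2R$. If it meets a replaced region, then it lies in that region together with its collar. It is then a multiple of the core, since a closed geodesic is not homotopic into a cusp.

Otherwise it is a closed geodesic of the metric before replacement. It lies in a region almost isometric to part of a lifted block or of $\mathcal N_K$. There it has small geodesic curvature, so it is homotopic to a closed geodesic shorter than $3R$. This contradicts Lemma 4.

The cores are twisting curves, lifts of $b_0$, and the two curves $\partial F$. The map $\alpha$ is nonzero on the first two kinds by admissibility, and on the third by §7.1. ∎

### 7.4 The branched cover

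Take $k>2R/\varepsilon_1$. The $A$-cover of $(M',g_1)$ has no closed geodesic shorter than $R$. Indeed, by Lemma 13 such a geodesic would project to the $j$-th power of a core, with $k\mid j$. Its length would be at least $k\varepsilon_1/1.01>R$.

It remains to fill the two cusps. In $\bar g$, their shapes are independent of $k$ and $n$. By (2) they satisfy
$$2\pi\operatorname{Area}/|\mu|^2>2R,$$
where $\mu$ is the meridian of $L_i$. Comparing lengths of short loops deep in a cusp shows that the Euclidean structures defined by $g_1$ and $\bar g$ are, up to scale, $1.01$-bilipschitz.

Choose $g_1$-horotori whose systole is $e^{-3R}$ times a Margulis constant. These flat tori range over a compact family independent of $k$ and $n$, and they have the required collars.

The map $\alpha$ sends each peripheral group $\mathbb Z^2$ onto $A$, with kernel $k\mathbb Z^2$. So the cover has two cusps, and their tori are the original ones scaled by $k$. Filling them along $k\mu$, as in §2.2, gives the manifold $M$.

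The curvature defects and, by (3), the total error are $O(k^{-2})$, uniformly in $n$. The ratio $\operatorname{Area}/|\mu|^2$ is scale invariant, so by (2) the two new cores have length greater than $R$ when $k$ is large.

Fix such a $k$, large enough that Theorem A applies to $M$, and then choose $n$ as in §7.3. In the filled metric, a closed geodesic shorter than $R$ cannot avoid the two new solid tori, by the first paragraph. It cannot meet one either, since it would then be a multiple of its core. So the filled metric has systole at least $R$.

By Theorem A, $M$ has a hyperbolic metric of systole at least $R/1.01$. Since $R$ was arbitrary, this and (5) prove Theorem 1. ∎
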